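\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,mathrsfs,enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bk}{\mathbf{k}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\title[Generic dynamo action of axisymmetric flows]{Generic dynamo action of axisymmetric flows in a bounded conductor}
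\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the induction operator $B\mapsto\curl(u\times B)+\varepsilon\Delta B$ in a bounded body of revolution, surrounded by an insulator or by a perfect conductor. The velocity $u$ is smooth, steady, incompressible and axisymmetric, and it vanishes at the wall. Formal expansions of Gilbert and Ponty predict that a stream surface satisfying an explicit inequality carries modes growing at a rate of order $\varepsilon^{1/3}$. This had been proved for circular cylinders. We prove it, with the predicted eigenvalues, for non-degenerate stream tori of any cross-section. The rest of the flow may have any number of cells and separatrices. It follows that an open and dense set of axisymmetric flows in a ball are dynamos for all small $\varepsilon$, and we give a polynomial example. The proof splits the field by a non-orthogonal projection and reduces its main component to a complex harmonic oscillator.
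\end{abstract}

\maketitle

\section{Motivations and questions}

\subsection{Main motivation}
This paper concerns the growing eigenfunctions of the \emph{induction operator}
$$\mathscr{L}_\varepsilon B:=\curl(u\times B)+\varepsilon\Delta B,\qquad \Div B=0,$$
in a smooth bounded domain $\cD\subset\R^3$, in the limit $\varepsilon\to0$. Here $u$ is a given steady incompressible flow. It is called a \emph{dynamo} at diffusivity $\varepsilon$ when
$$\gamma(\varepsilon):=\sup\{\Re\lambda\mid\lambda\in\sigma(\mathscr L_\varepsilon)\}>0.$$
We take $\cD$ and $u$ invariant under the rotations about an axis. Cowling's theorem \cite{Cowling} then forbids the growth of axisymmetric magnetic fields. It says nothing about the other fields, which leaves the following question.
\begin{center}
{\bf Q1:} \emph{Is a typical axisymmetric flow a dynamo for all small $\varepsilon$?}
\end{center}
We show that the answer is yes for flows that vanish at the wall.

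\subsection{Physical background}
The equation $\partial_tB=\mathscr L_\varepsilon B$ governs a weak magnetic field in a moving conducting fluid, and $\varepsilon^{-1}$ is the magnetic Reynolds number. A ball of fluid surrounded by an insulator is the basic model of a planetary core. The search for simple steady flows generating a field in this setting goes back to Bullard and Gellman \cite{BG}. Dudley and James \cite{DJ} found numerically that one or two axisymmetric rolls with swirl are enough, and flows of this kind have guided the design of liquid sodium experiments.

At small $\varepsilon$, the expected mechanism is that of Ponomarenko's screw dynamo \cite{Pon}. The shear between neighbouring stream surfaces turns the normal component of $B$ into a tangential one. Diffusion along the curved surfaces regenerates a small normal component. This loop competes with the dissipation enhanced by the shear, which is of the same order.

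\subsection{Known results}
The first existence proofs for dynamos in a ball, by Backus \cite{Backus} and Herzenberg \cite{Herz}, use specially designed motions. Gailitis \cite{Gai} obtained an axisymmetric example, made of two rings, in the limit of thin rings. G.~O.~Roberts \cite{Rob} showed that almost all spatially periodic motions of an unbounded conductor are dynamos. His fields vary on scales much larger than the period, so this argument is not available in a fixed bounded domain.

For smooth helical flows on circular cylinders, the modes with growth rate of order $\varepsilon^{1/3}$ were computed formally by Gilbert \cite{Gil} and by Ruzmaikin, Sokoloff and Shukurov \cite{RSS}. Gilbert and Ponty \cite{GP} extended the expansion to stream surfaces of general shape; see also Soward \cite{Sow}. Latter and Ivers \cite{LI} compared it with numerical eigenvalues for single rolls in a ball.

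On the rigorous side, G\'erard-Varet and Rousset \cite{GVR} studied the Ponomarenko mechanism for a shear layer. The result closest to ours is due to Navarro-Fern\'andez and Villringer \cite{NV}, who justified Gilbert's asymptotics for smooth flows on circular cylinders. In that geometry, two continuous symmetries reduce the eigenvalue problem to ordinary differential equations. Recently, Coti Zelati, Sorella and Villringer \cite{CSV} constructed an open set of smooth steady fast dynamos on the three-torus. Their mechanism is chaotic stretching, which axisymmetric flows do not have.

To our knowledge, the Gilbert--Ponty modes have not been shown to exist outside the cylindrical geometry, and {\bf Q1} has remained open. There are two obstacles. First, diffusion couples all the harmonics along a meridional streamline. Second, an approximate eigenfunction of a non-normal operator need not be close to a true one. One must therefore control the resolvent in the whole domain, including the axis, the wall and the hyperbolic stagnation points.

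\subsection{Model operator}\label{sec:model}
Let $(r,\phi,x_3)$ be cylindrical coordinates and let $K:=e_3\times x=\partial_\phi$. An axisymmetric incompressible flow vanishing on $\partial\cD$ can be written as
\begin{equation}\label{eq:u}
u=v+\Omega K,\qquad v=\nabla\psi\times\nabla\phi,\qquad K\times u=\nabla\psi,
\end{equation}
where $\psi$, $\Omega$ and the meridional field $v$ are smooth on $\overline\cD$ and axisymmetric.

A \emph{stream torus} is the surface obtained by rotating a non-constant periodic orbit of $v$. Stream tori come in one-parameter families, labelled locally by $s=\psi$. Near each of them there are angles $\vartheta,\varphi\in\R/2\pi\Z$, with $\vartheta$ and $\varphi-\phi$ axisymmetric, such that
\begin{equation}\label{eq:angles}
K=\partial_\varphi,\qquad u=\omega_1(s)\partial_\vartheta+\omega_2(s)\partial_\varphi,\qquad dx=\omega_1(s)^{-1}\,ds\,d\vartheta\,d\varphi.
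\end{equation}
Here $2\pi/\omega_1>0$ is the period of $v$, and $\omega_2=\langle\Omega\rangle$, where $\langle\cdot\rangle$ is the mean over $\vartheta$. Indeed, one takes $\vartheta$ proportional to the time along $v$ and solves $v\cdot\nabla(\varphi-\phi)=\omega_2-\Omega$.

We call a stream torus \emph{sheared} if $\omega_1'\neq0$. On sheared tori we set
\begin{equation}\label{eq:nucq}
\nu:=-\frac{\omega_2'}{\omega_1'},\qquad c:=\omega_2+\nu\omega_1,\qquad q:=\omega_2''+\nu\omega_1''.
\end{equation}
Then $\nu'=-q/\omega_1'$ and $c'=\omega_1\nu'$. The frequency $n\omega_1+m\omega_2$ of the wave $e^{i(n\vartheta+m\varphi)}$ is stationary in $s$ where $\nu=n/m$. On that torus, the wave turns about the axis with angular velocity $c$. With $\bt:=\partial_\vartheta-\nu\partial_\varphi$ and $\bk:=\nabla\varphi+\nu\nabla\vartheta$, we define
\begin{equation}\label{eq:coeff}
a:=\langle|\nabla\psi|^2\rangle,\quad a_1:=\langle\nabla\psi\cdot\bk\rangle,\quad d:=\langle|\bk|^2\rangle-\frac{a_1^2}{a},\quad \alpha:=-2\big\langle\nabla^2\psi(\bt,\bk)\big\rangle.
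\end{equation}
We have $d>0$, because $\bk\cdot K=1$ and $\nabla\psi\cdot K=0$.

Fix a sheared torus $s=s_0$ with $q\neq0$. Put $h=\varepsilon^{1/3}$, $m=\kappa/h$, $n=\nu m$ and $y=(s-s_0)/h$. Consider a field proportional to $e^{i(n\vartheta+m\varphi)}$, with tangential part $f(y)\bt$ and with $B\cdot\nabla\psi=hg(y)$. Formally, $h^{-1}(\mathscr L_\varepsilon+imc)$ acts on $(f,g)$ as
\begin{equation}\label{eq:model}
\mathscr M:=\begin{pmatrix}0&\omega_1'\\ i\kappa\alpha&0\end{pmatrix}-\mathscr H,\qquad
\mathscr H:=a\Big(D_y+\frac{\kappa a_1}{a}\Big)^2+\kappa^2d+\frac i2\kappa qy^2,
\end{equation}
where $D_y=-i\partial_y$ and the coefficients are frozen at $s_0$.

Up to a gauge transformation, $\mathscr H$ is a complex harmonic oscillator (see, e.g., \cite{Davies}). The equation $\mathscr Hp=zp$ has a non-zero solution $p\in L^2(\R)$ exactly when $z$ is one of the numbers
$$\Lambda_j:=\kappa^2d+(2j+1)\sqrt{i\kappa qa/2},\qquad j=0,1,\dots$$
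These solutions are Schwartz functions, and the same holds for $\mathscr H^*$ and $\overline{\Lambda_j}$. All square roots are taken with non-negative real part. By putting the matrix in \eqref{eq:model} in triangular form, we see that $\mathscr M-z$ has a non-trivial kernel in $L^2(\R)^2$ exactly when $z$ is one of the numbers
\begin{equation}\label{eq:zeta}
\zeta_j^\pm:=\pm\sqrt{i\kappa\alpha\omega_1'}-\Lambda_j.
\end{equation}
In particular,
\begin{equation}\label{eq:G}
\Re\zeta_0^+=G\sqrt\kappa-d\kappa^2,\qquad G:=\sqrt{|\alpha\omega_1'|/2}-\tfrac12\sqrt{a|q|}.
\end{equation}
Up to notation, this is the formal theory of \cite{GP}. We shall deduce the answer to {\bf Q1} from the answer to a more precise question.
\begin{center}
{\bf Q2:} \emph{Do the unstable eigenvalues of $\mathscr M$ give eigenvalues of $\mathscr L_\varepsilon$?}
\end{center}

\section{About the main results and their proofs}

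\subsection{Statement of the main results}
Let $\cD\subset\R^3$ be a smooth, bounded, connected open set, invariant under the rotations about the $x_3$-axis. We treat two boundary conditions at once:
\begin{itemize}
\item for an \emph{insulating exterior}, $\mathcal O:=\R^3$ and
$$V:=\{B\in H^1(\R^3)^3\mid\Div B=0,\ \curl B=0\text{ outside }\overline\cD\};$$
\item for a \emph{perfectly conducting wall}, $\mathcal O:=\cD$ and
$$V:=\{B\in H^1(\cD)^3\mid\Div B=0,\ B\text{ is tangent to }\partial\cD\}.$$
\end{itemize}
The operator $\mathscr L_\varepsilon$ acts in the closure of $V$ in $L^2(\mathcal O)^3$, and it is defined by
\begin{equation}\label{eq:form}
\int_{\mathcal O}\mathscr L_\varepsilon B\cdot\overline W\,dx=\int_\cD(u\times B-\varepsilon\curl B)\cdot\curl\overline W\,dx\qquad\text{for all }W\in V.
\end{equation}
On $V$, the norm $\|B\|+\|\curl B\|$ is equivalent to the $H^1$ norm. The embedding of $V$ in $L^2$ is compact; in the insulating case this uses the decay at infinity given by the Biot--Savart law. Thus $\mathscr L_\varepsilon$ has compact resolvent.

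We write $[X,Y]=X\cdot\nabla Y-Y\cdot\nabla X$. A vector field has \emph{azimuthal number} $m$ if $[K,B]=imB$, and a scalar function has azimuthal number $m$ if $K\cdot\nabla f=imf$. The operator $\mathscr L_\varepsilon$ commutes with rotations, so it preserves the azimuthal number.

\begin{assumption}[Assumptions on the flow]\label{ass:u}
The field $u\in C^\infty(\overline\cD;\R^3)$ is axisymmetric and divergence-free, and $u=0$ on $\partial\cD$.
\end{assumption}

Let $Z:=\{x\in\overline\cD\mid v(x)=0\}$. This compact set contains $\partial\cD$, so $0\in\Omega(Z)$.

\begin{assumption}[Assumptions on the torus]\label{ass:T}
The stream torus $\cT_0$, with label $s_0$, is sheared. With $c_0:=c(s_0)$, it has the following properties.
\begin{enumerate}[(i)]
\item $0<a|q|<2|\alpha\omega_1'|$ on $\cT_0$. Equivalently, $q\neq0$ and $G>0$.
\item $c_0\notin\Omega(Z)$.
\item $q\neq0$ on every sheared torus on which $c=c_0$.
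\end{enumerate}
\end{assumption}

\begin{theorem}\label{thm:main}
Let Assumptions \ref{ass:u} and \ref{ass:T} hold, and let $\kappa>0$ and $j\geq0$ be such that $\Re\zeta_j^+>0$ on $\cT_0$. Let $m=m(\varepsilon)$ and $n=n(\varepsilon)$ be integers with
$$\varepsilon^{1/3}m\to\kappa,\qquad n=m\nu(s_0)+O(1),$$
and define $s_\varepsilon$ near $s_0$ by $\nu(s_\varepsilon)=n/m$. Then, as $\varepsilon\to0$, the operator $\mathscr L_\varepsilon$ has an eigenfunction $B_\varepsilon$ of azimuthal number $m$ with eigenvalue
\begin{equation}\label{eq:main}
\lambda_\varepsilon=-i\big(n\omega_1(s_\varepsilon)+m\omega_2(s_\varepsilon)\big)+\varepsilon^{1/3}\zeta_j^++o(\varepsilon^{1/3}).
\end{equation}
If $\cT_0$ is the only sheared torus on which $c=c_0$, and if $\|B_\varepsilon\|_{L^2(\mathcal O)}=1$, then
\begin{equation}\label{eq:loc}
\lim_{A\to\infty}\ \limsup_{\varepsilon\to0}\int_{\{\dist(x,\cT_0)\geq A\varepsilon^{1/3}\}}|B_\varepsilon|^2\,dx=0.
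\end{equation}
\end{theorem}

\begin{corollary}\label{cor:rate}
Let Assumption \ref{ass:u} hold. If some sheared torus satisfies conditions {\rm(i)} and {\rm(ii)} of Assumption \ref{ass:T}, then, with $G$ and $d$ computed on this torus,
$$\liminf_{\varepsilon\to0}\varepsilon^{-1/3}\gamma(\varepsilon)\geq\frac34\,\frac{G^{4/3}}{(4d)^{1/3}}>0.$$
\end{corollary}

Our second theorem answers {\bf Q1}.

\begin{theorem}\label{thm:generic}
~
\begin{enumerate}[\rm(a)]
\item Suppose that the meridional section $\cD\cap\{\phi=0,\,r>0\}$ is simply connected, as it is for a ball, a spherical shell or a solid torus. Among the flows satisfying Assumption \ref{ass:u}, there is a set, open and dense in the $C^\infty$ topology, on which
\begin{equation}\label{eq:dynamo}
\liminf_{\varepsilon\to0}\varepsilon^{-1/3}\gamma(\varepsilon)>0.
\end{equation}
\item In the unit ball, \eqref{eq:dynamo} holds for every $\tau\neq0$ for the flow
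$$u=\curl\big((1-|x|^2)^2K\big)+\tau(1-|x|^2)K.$$
\end{enumerate}
\end{theorem}

\begin{remark}
~
\begin{enumerate}[(i)]
\item For a flow on circular cylinders, labelled by their radius $\varrho$, the inequality $G>0$ becomes $\varrho\,|\omega_1''/\omega_1'-\omega_2''/\omega_2'|<4$. This is the criterion of \cite{Gil}.
\item Conditions (ii) and (iii) of Assumption \ref{ass:T} are the only ones that involve the flow away from $\cT_0$. The critical points of $\psi$ may be hyperbolic, degenerate or non-isolated.
\item Some flows must be excluded in Theorem \ref{thm:generic}(a). For instance, a flow in a ball with $v=0$ is not a dynamo, by the toroidal theorem \cite{BG}.
\item We do not prove a matching upper bound on $\gamma(\varepsilon)$. Modes that turn with a hyperbolic circular streamline are outside our analysis and may grow faster.
\item The proof uses both the axial symmetry and the no-slip condition. The flow in Theorem \ref{thm:generic}(b) is a no-slip analogue of the single roll of \cite{DJ}. The original flows of \cite{DJ} slip along the wall and are not covered.
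\end{enumerate}
\end{remark}

\subsection{Sketch of the proof}
The quadratic form of $\mathscr L_\varepsilon$ contains the stretching term $\Re\int(B\cdot\nabla u)\cdot\overline B$. This term is of order one, whereas the growth rates in \eqref{eq:main} are of order $h=\varepsilon^{1/3}$. The numerical range is therefore too large to locate these eigenvalues.

Averseng, Frantz, H\'erau and Raymond \cite{AFHR} met the same obstruction for the Bloch--Torrey operator. They regard a complex Schr\"odinger operator in the slow variable as a shift of the spectral parameter of a non-self-adjoint fibre operator, a viewpoint that we adopt for the model \eqref{eq:model}. They then split the unknown by a non-orthogonal projection onto an eigenvector of the fibre. The complementary part satisfies a better estimate, and the projected part solves a scalar problem to which the quadratic form can be applied.

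Our splitting resembles theirs. Here the slow variable is $\psi$. The fibre operator is the Lie derivative $[w,\cdot\,]$ along the velocity $w=u-cK$ in the frame turning with the wave. It annihilates $w$, and we use the projection
$$\Pi B=(\ell\cdot B)\,w,\qquad\text{where }\ell\cdot w=1.$$
The field $(\mathrm{Id}-\Pi)B$ is determined by $w\times B$. In \cite{AFHR}, the complementary part is estimated with an operator-valued parametrix. Our fibres degenerate on the separatrices, and we use instead the exact identity
\begin{equation}\label{eq:cartan_intro}
im\;w\times B=\nabla(B\cdot\nabla\psi)+K\times[w,B].
\end{equation}
The function $B\cdot\nabla\psi$ is transported without stretching, like the scalar quantities in the classical antidynamo theorems \cite{Cowling,BG}, and this bounds its gradient. Since $m\approx\kappa/h$, the identity \eqref{eq:cartan_intro} gives $w\times B=O(h)$ in the whole domain.

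The function $\ell\cdot B$ then solves a scalar advection--diffusion equation with a source of size $h$. We show that it concentrates within $O(h)$ of the tori on which $c=c_0$, where the rescaled equation converges to \eqref{eq:model}. In that system, $\mathscr H$ shifts the spectral parameter of a $2\times2$ matrix, and a spectral projection of this matrix leaves a scalar oscillator. Finally, as in \cite[Appendix C]{AFHR}, we detect an eigenvalue by applying the resolvent to one well-chosen field along a small circle.

\subsection{Organization of the paper}
Section \ref{sec:reduction} deduces Theorem \ref{thm:main} and Corollary \ref{cor:rate} from two propositions on sequences of solutions. Section \ref{sec:complement} contains the global estimates, starting with the one for $(\mathrm{Id}-\Pi)B$. Section \ref{sec:range} studies $\Pi B$ and proves the two propositions. Theorem \ref{thm:generic} is proved in Section \ref{sec:generic}. Appendix \ref{app:wall} shows that the field is negligible near the wall.

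\subsection{Notation}
We denote the $L^2$ norm and inner product by $\|\cdot\|$ and $(\cdot,\cdot)$, and we always have $h=\varepsilon^{1/3}$. A \emph{shell} is the union of the stream tori with labels in a compact interval, within one system of coordinates \eqref{eq:angles}. Every shell lies in the interior of a larger one. Constants $C$ do not depend on $h$. In estimates on a shell, they may depend on the shell.

\section{Reduction to a concentration property}\label{sec:reduction}

\subsection{Admissible sequences and resonant tori}
In Sections \ref{sec:reduction}--\ref{sec:range} and in Appendix \ref{app:wall}, the hypotheses of Theorem \ref{thm:main} are in force and $h$ runs through a sequence tending to $0$. We set
$$c_h:=c(s_\varepsilon)=c_0+O(h),\qquad w:=u-c_hK.$$
Note that $mc_h=n\omega_1(s_\varepsilon)+m\omega_2(s_\varepsilon)$.

\begin{definition}[Admissible sequence]
A sequence $(B_h,\zeta_h,F_h)$ is \emph{admissible} if the following conditions hold.
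\begin{enumerate}[(i)]
\item $B_h$ lies in the domain of $\mathscr L_\varepsilon$, has azimuthal number $m$, and satisfies
$$(-imc_h+h\zeta_h-\mathscr L_\varepsilon)B_h=F_h.$$
\item $\zeta_h$ converges to a limit $\zeta$ with $\Re\zeta>0$.
\item $F_h$ is smooth and supported in a fixed compact subset of $\cD\cap\{r>0\}$, and $F_h\cdot\nabla\psi=0$.
\item $\|B_h\|+h^{-1}\|F_h\|$ is bounded.
\end{enumerate}
\end{definition}

A sheared torus on which $c=c_0$ is called \emph{resonant}. By Assumption \ref{ass:T}(iii), $c'\neq0$ on such a torus, so there are at most countably many of them. Given a resonant torus with label $s_*$, let $s_h=s_*+O(h)$ be the solution of $c(s_h)=c_h$, and let $n_h$ be an integer nearest to $m\nu(s_h)$. We set
$$\sigma_h:=h^{-1}\omega_1(s_h)\big(n_h-m\nu(s_h)\big).$$
After a diagonal extraction, we may assume that $\sigma_h$ has a limit $\sigma\in[-\infty,+\infty]$ for every resonant torus. We call $\sigma$ the \emph{detuning} of the torus. For $\cT_0$ we have $s_h=s_\varepsilon$, $n_h=n$ and $\sigma_h=0$.

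The \emph{profile}, at a resonant torus, of a scalar function $Y$ of azimuthal number $m$ is the function
$$(y,\vartheta)\longmapsto h^{1/2}e^{-i(n_h\vartheta+m\varphi)}\,Y(s_h+hy,\vartheta,\varphi).$$

\begin{proposition}[Concentration]\label{prop:conc}
Consider an admissible sequence with $\|B_h\|=1$ and $\|F_h\|=o(h)$. Every weak limit of the measures $|B_h|^2dx$ is a probability measure carried by the resonant tori with finite detuning. Moreover, each resonant torus has a neighbourhood $\mathcal U$ such that, for all large $A$,
\begin{equation}\label{eq:tail}
\limsup_{h\to0}\int_{\mathcal U\cap\{|s-s_h|\geq Ah\}}|B_h|^2\,dx\leq CA^{-1/3}.
\end{equation}
\end{proposition}

\begin{proposition}[Limit equation]\label{prop:limit}
Consider an admissible sequence and a resonant torus with finite detuning $\sigma$. Let $\mathscr M$ be the model operator of this torus. Suppose that the profile of $h^{-1}F_h\cdot\nabla\vartheta$ converges in $L^2_{\rm loc}$ to a function $f_0(y)$. Then, along a subsequence, the profiles of $B_h\cdot\nabla\vartheta$ and $h^{-1}B_h\cdot\nabla\psi$ converge in $L^2_{\rm loc}$ to functions $f,g\in L^2(\R)$ of $y$ alone, and
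\begin{equation}\label{eq:limit}
(\zeta+i\sigma-\mathscr M)\binom fg=\binom{f_0}0
\end{equation}
in the sense of distributions. If $f=0$, then $\int_{\{|s-s_h|\leq Ah\}}|B_h|^2dx\to0$ along this subsequence, for every $A$.
\end{proposition}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main} using Propositions \ref{prop:conc} and \ref{prop:limit}]
We restrict $\mathscr L_\varepsilon$ to fields of azimuthal number $m$, and we write $\zeta_*=\zeta_j^+$. Suppose that \eqref{eq:main} fails. Then there are $\delta_0\in(0,\Re\zeta_*)$ and a sequence $h\to0$ such that $-imc_h+h\zeta$ lies in the resolvent set whenever $|\zeta-\zeta_*|\leq\delta_0$. We extract a subsequence along which all the detunings exist.

\smallskip
\noindent 1. \emph{The circle.} Let $\mathcal E$ be the set of all numbers $\zeta_l^\pm-i\sigma$, with $l\geq0$, computed on all resonant tori with finite detuning. This set is countable. We can therefore choose $\delta\in(0,\delta_0)$ such that the circle $|\zeta-\zeta_*|=\delta$ does not meet $\mathcal E$.

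\smallskip
\noindent 2. \emph{The source.} Let $p_*\neq0$ be a Schwartz function with $\mathscr H^*p_*=\overline{\Lambda_j}p_*$, where $\mathscr H$ is the oscillator of $\cT_0$. Choose $f_0\in C_c^\infty(\R)$ with $(f_0,p_*)\neq0$. Near $\cT_0$, set
$$F_h:=h^{1/2}f_0\Big(\frac{s-s_\varepsilon}{h}\Big)e^{i(n\vartheta+m\varphi)}\Big(\partial_\vartheta-\frac nm\partial_\varphi\Big),$$
and extend it by zero. By \eqref{eq:angles}, this field is divergence-free, so it belongs to $V$. It satisfies $F_h\cdot\nabla\psi=0$ and $\|F_h\|\leq Ch$. The function
$$B_h(\zeta):=(-imc_h+h\zeta-\mathscr L_\varepsilon)^{-1}F_h$$
is holomorphic near the disc $|\zeta-\zeta_*|\leq\delta$. The maximum $M_h$ of its norm on this disc is thus attained at a point $\zeta_h$ of the circle.

\smallskip
\noindent 3. \emph{The sequence $M_h$ is bounded.} Otherwise, along a subsequence, $M_h\to\infty$ and $\zeta_h$ tends to a point $\zeta$ of the circle. Proposition \ref{prop:conc} applies to $(B_h(\zeta_h)/M_h,\zeta_h,F_h/M_h)$. After a further extraction, the limit measure gives positive mass to some resonant torus with finite detuning. By \eqref{eq:tail}, the mass in $\{|s-s_h|\leq Ah\}$ is bounded below if $A$ is large. Proposition \ref{prop:limit} then gives a solution of \eqref{eq:limit} with $f\neq0$ and zero right-hand side. Hence $\zeta\in\mathcal E$, which contradicts step 1.

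\smallskip
\noindent 4. \emph{Conclusion.} By step 3, the sequence $(B_h(\zeta_*),\zeta_*,F_h)$ is admissible. Proposition \ref{prop:limit}, applied to $\cT_0$, gives $f,g\in L^2(\R)$ such that
$$(\zeta_*+\mathscr H)f=\omega_1'g+f_0,\qquad(\zeta_*+\mathscr H)g=i\kappa\alpha f.$$
Let $\mu:=\sqrt{i\kappa\alpha\omega_1'}\neq0$ and $p:=\mu f+\omega_1'g$. Since $\zeta_*=\mu-\Lambda_j$, we obtain $(\mathscr H-\Lambda_j)p=\mu f_0$. Pairing with $p_*$ gives $(f_0,p_*)=0$. This contradiction proves \eqref{eq:main}.

\smallskip
Normalized eigenfunctions associated with \eqref{eq:main} form admissible sequences with $F_h=0$. If $\cT_0$ is the only resonant torus, Proposition \ref{prop:conc} shows that their mass outside $\mathcal U$ tends to $0$. Then \eqref{eq:loc} follows from \eqref{eq:tail}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rate}]
Conditions (i) and (ii) persist on nearby tori, and $c$ is a local diffeomorphism there. Condition (iii) says that $c_0$ is a regular value of the function $c$ on the manifold of sheared tori. By Sard's theorem, it holds for almost every nearby torus. We apply Theorem \ref{thm:main} to these tori with $j=0$ and $\kappa=(G/4d)^{2/3}$, which maximizes \eqref{eq:G}. The result follows from the continuity of $G$ and $d$.
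\end{proof}

\section{Global estimates and the range of \texorpdfstring{$\mathrm{Id}-\Pi$}{Id - Pi}}\label{sec:complement}

We fix an admissible sequence and drop the index $h$ from $B_h$ and $F_h$. We may assume $\Re\zeta_h\geq0$. A family of functions $\mathcal N$ is called \emph{negligible} if $\sup|r^{-l}\mathcal N|=O(h^N)$ for all fixed $l$ and $N$.

By Lemma \ref{lem:wall}, we can cut $B$ off near the wall. This changes $B$ by $O(h^\infty)$ in $L^2(\mathcal O)$, and for small $h$ it does not change $B$ on a given compact subset of $\cD$. \emph{In Sections \ref{sec:complement} and \ref{sec:range}, $B$ denotes the truncated field.} It belongs to $C_c^\infty(\cD)$, has azimuthal number $m$, and satisfies
\begin{equation}\label{eq:B}
h\zeta_hB+[w,B]-h^3\Delta B=F+\mathcal N,\qquad\Div B=\mathcal N',
\end{equation}
where $\mathcal N$ and $\mathcal N'$ are negligible and supported within $h^{3/2}$ of the wall.

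The Cartesian components of $B$ contain only the harmonics $m$ and $m\pm1$ in $\phi$. Hence $B$ vanishes to order $m-1$ on the axis. This justifies the integrations by parts below, which involve fixed negative powers of $r$.

\subsection{The projection \texorpdfstring{$\Pi$}{Pi} and its properties}
By Assumption \ref{ass:T}(ii), the smooth function $|v|^2+(\Omega-c_h)^2$ is bounded below on $\overline\cD$ by a positive constant, for small $h$. We define
$$\ell:=\frac{v+(\Omega-c_h)\nabla\phi}{|v|^2+(\Omega-c_h)^2},\qquad b:=\ell\cdot B,\qquad E:=w\times B,\qquad\beta:=B\cdot\nabla\psi.$$
Since $\ell\cdot w=1$, the map $\Pi:B\mapsto bw$ is a projection, and
\begin{equation}\label{eq:split}
B=bw-\ell\times E.
\end{equation}
We have $\ell=\ell_0+\ell_1\nabla\phi$, where the field $\ell_0$ and the function $\ell_1$ are smooth on $\overline\cD$, uniformly in $h$. The field $\nabla\phi$ is horizontal, harmonic and curl-free off the axis, and the horizontal part of $w$ is $O(r)$. Therefore
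\begin{equation}\label{eq:ell}
|\ell|+|\curl\ell|+|(\partial_i\ell)\cdot w|\leq Cr^{-1},\qquad|\nabla\ell|+|\Delta\ell|\leq Cr^{-2}.
\end{equation}
The bound on $\curl\ell$ is the reason for this choice of $\ell$. It can fail for the orthogonal projection at the zeros of $w$ on the axis.

\begin{proposition}[Global estimates]\label{prop:global}
We have
\begin{gather}
\|\nabla\beta\|\leq C,\qquad\|E\|\leq Ch,\qquad\|\nabla E\|\leq Ch^{-1/2},\qquad\|(\mathrm{Id}-\Pi)B\|\leq Ch^{1/2},\label{eq:g1}\\
\|b/r\|+h\|\nabla b\|\leq C.\label{eq:g2}
\end{gather}
Moreover, for every axisymmetric $\chi\in C^\infty(\overline\cD)$,
\begin{equation}\label{eq:g3}
|(w\cdot\nabla b,\chi b)|\leq Ch\|\chi\|_{C^1}.
\end{equation}
\end{proposition}

We use two elementary facts. First, a vector field $Y$ of azimuthal number $m$ satisfies $K\cdot\nabla Y=imY+e_3\times Y$. Since $hm\to\kappa>0$, this gives the pointwise bound
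\begin{equation}\label{eq:hardy}
|Y|/r\leq Ch|\nabla Y|,
\end{equation}
which also holds for scalar functions of azimuthal number $m$.

Second, for a matrix-valued or row-valued function $\mathsf a$, we have
\begin{equation}\label{eq:leibniz}
\mathsf a\Delta B=\Delta(\mathsf aB)-2\sum_i\partial_i\big((\partial_i\mathsf a)B\big)+(\Delta\mathsf a)B.
\end{equation}
Hence, by \eqref{eq:hardy}, for a test function $W$ of azimuthal number $m$,
\begin{equation}\label{eq:comm}
\big|(\mathsf a\Delta B-\Delta(\mathsf aB),W)\big|\leq C\int N_{\mathsf a}|\nabla W|\,dx,\qquad N_{\mathsf a}:=\sum_i|(\partial_i\mathsf a)B|+r|(\Delta\mathsf a)B|.
\end{equation}

\subsection{A weighted energy estimate}

\begin{lemma}\label{lem:weight}
Let $\rho:=1+h/r^2$. Then
$$h^{3/2}\|\rho\nabla B\|+\|\rho^{3/2}B\|\leq C,\qquad h^{3/2}\|\rho\nabla E\|+\|\rho^{3/2}E\|\leq C(\|E\|+h).$$
\end{lemma}

\begin{proof}
Let $\mathsf a$ be either the identity or the matrix of $w\times\cdot\,$, and let $Y=\mathsf aB$. Since $\Div w=0$, we have $w\times[w,B]=w\cdot\nabla E+(Dw)^TE$. In both cases, \eqref{eq:B} therefore gives
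$$w\cdot\nabla Y-h^3\mathsf a\Delta B=O(|Y|)+\mathsf a(F+\mathcal N).$$
We pair this equation with $\rho^2Y$ and take real parts. Since $|w\cdot\nabla r|\leq Cr$, we have $|w\cdot\nabla\rho|\leq C\rho$, so the transport term is $O(\|\rho Y\|^2)$. Since $|\nabla\rho|\leq2\rho/r$, the bound \eqref{eq:hardy} gives
$$|\nabla(\rho^2Y)-\rho^2\nabla Y|\leq Ch\rho^2|\nabla Y|.$$
The weight $\rho$ is bounded on $\supp F$. By \eqref{eq:comm} and Young's inequality,
\begin{equation}\label{eq:w1}
h^3\|\rho\nabla Y\|^2\leq C\big(\|\rho Y\|^2+h^2+h^3\|\rho N_{\mathsf a}\|^2\big).
\end{equation}

By \eqref{eq:hardy} again, $(\rho-1)|Y|^2\leq Ch^3|\nabla Y|^2$. Moreover, $\rho^2\leq M^{-1}\rho^2(\rho-1)+(M+1)^2$ for every $M>0$. Taking $M$ large, we can replace $\|\rho Y\|$ by $\|Y\|$ in \eqref{eq:w1}, and we obtain
$$h^3\|\rho\nabla Y\|^2+\|\rho^{3/2}Y\|^2\leq C\big(\|Y\|^2+h^2+h^3\|\rho N_{\mathsf a}\|^2\big).$$
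For $Y=B$ we have $N_{\mathsf a}=0$, which gives the first estimate. For $Y=E$ we have $N_{\mathsf a}\leq C|B|$, and the second estimate follows from the first.
\end{proof}

\subsection{Proof of Proposition \ref{prop:global}}
~

\smallskip
\noindent 1. \emph{The normal component.} Since $w\cdot\nabla\psi=0$, we have $\nabla\psi\cdot[w,B]=w\cdot\nabla\beta$. As $F\cdot\nabla\psi=0$, equation \eqref{eq:B} gives
\begin{equation}\label{eq:beta}
h\zeta_h\beta+w\cdot\nabla\beta-h^3\nabla\psi\cdot\Delta B=\nabla\psi\cdot\mathcal N.
\end{equation}
We pair with $\beta$, take real parts, and use \eqref{eq:comm} and $\Re\zeta_h\geq0$. This gives
$$h^3\|\nabla\beta\|^2\leq Ch^3\|B\|\,\|\nabla\beta\|+O(h^\infty),$$
and hence $\|\nabla\beta\|\leq C$.

\smallskip
\noindent 2. \emph{The field $E$.} Since $K$ is a Killing field, $[K,E]=\nabla(K\cdot E)-K\times\curl E$. Here $[K,E]=imE$. By \eqref{eq:u}, $K\cdot E=B\cdot(K\times w)=\beta$. Finally, $\curl E=-[w,B]+w\Div B$. This proves \eqref{eq:cartan_intro} up to a negligible term. By \eqref{eq:B},
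$$imE=\nabla\beta+K\times\big(h^3\Delta B-h\zeta_hB+F\big)+\text{negligible terms}.$$
We pair with $E$ and integrate by parts once. Step 1 and Lemma \ref{lem:weight} yield
$$m\|E\|^2\leq C\|E\|+Ch^3\|\nabla B\|\big(\|\nabla E\|+\|E\|\big)\leq C(\|E\|+h).$$
Since $m\geq h^{-1}/C$, it follows that $\|E\|\leq Ch$. Using Lemma \ref{lem:weight} again, with $r^{-2}\leq\rho/h$, we get
\begin{equation}\label{eq:Er}
\|\nabla E\|\leq Ch^{-1/2},\qquad\|E/r\|\leq Ch^{1/2},\qquad\|E/r^3\|\leq Ch^{-1/2}.
\end{equation}
Together with \eqref{eq:split} and \eqref{eq:ell}, this proves \eqref{eq:g1}.

\smallskip
\noindent 3. \emph{The function $b$.} Since $\ell\cdot w$ is constant, the Lie derivative along $w$ of the one-form $\ell$ is $\curl\ell\times w$. Thus $\ell\cdot[w,B]=w\cdot\nabla b-\curl\ell\cdot E$, and
\begin{equation}\label{eq:b}
h\zeta_hb+w\cdot\nabla b-h^3\Delta b=S,
\end{equation}
where
$$S:=\curl\ell\cdot E+\ell\cdot(F+\mathcal N)+h^3(\ell\cdot\Delta B-\Delta b).$$
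By \eqref{eq:split} and \eqref{eq:ell}, $N_\ell\leq C(|b|/r+|E|/r^3)$. Hence \eqref{eq:hardy} and \eqref{eq:Er} give
$$\|N_\ell\|\leq C\big(h\|\nabla b\|+h^{-1/2}\big).$$
Let $W=\chi b$ with $\chi$ smooth and axisymmetric. Using $|\curl\ell|\leq C/r$ and \eqref{eq:comm}, we find
\begin{equation}\label{eq:S}
|(S,W)|\leq Ch\|W/r\|+Ch^3\|N_\ell\|\,\|\nabla W\|\leq C\big(h^2+h^4\|\nabla b\|\big)\|\nabla W\|.
\end{equation}
For $\chi=1$, pairing \eqref{eq:b} with $b$ gives $h^3\|\nabla b\|\leq C(h^2+h^4\|\nabla b\|)$. Thus $h\|\nabla b\|\leq C$, and \eqref{eq:g2} follows from \eqref{eq:hardy}. For general $\chi$, we now have $\|W\|+h\|\nabla W\|\leq C\|\chi\|_{C^1}$. Then \eqref{eq:b} and \eqref{eq:S} give \eqref{eq:g3}. \qed

\section{Analysis on the range of \texorpdfstring{$\Pi$}{Pi}}\label{sec:range}

\subsection{The equations on a shell}
On a shell, we set
$$f_h:=B\cdot\nabla\vartheta,\qquad g_h:=h^{-1}\beta.$$
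By \eqref{eq:split} and Proposition \ref{prop:global}, $h\nabla B$ is bounded in $L^2$ of the shell. By \eqref{eq:hardy}, $\|\beta\|\leq Ch$. We also have $\nabla\vartheta\times E=f_hw-\omega_1B$. Therefore, on the shell,
\begin{equation}\label{eq:shell}
\|f_h\|+\|g_h\|+h\|\nabla f_h\|+h\|\nabla g_h\|\leq C,\qquad B=f_h\,\frac w{\omega_1}+O_{L^2}(h).
\end{equation}
Since $w\cdot\nabla\vartheta=\omega_1(\psi)$, we have $\nabla\vartheta\cdot[w,B]=w\cdot\nabla f_h-\omega_1'\beta$. So \eqref{eq:B}, \eqref{eq:beta} and \eqref{eq:leibniz} give
\begin{align}
(\zeta_h+h^{-1}w\cdot\nabla-h^2\Delta)f_h&=\omega_1'g_h+h^{-1}F\cdot\nabla\vartheta+O_{L^2}(h),\label{eq:f}\\
(\zeta_h+h^{-1}w\cdot\nabla-h^2\Delta)g_h&=-2h\Div\big((\nabla^2\psi)B\big)+O_{L^2}(h).\label{eq:g}
\end{align}

The operator $w\cdot\nabla$ multiplies the harmonic $e^{i(l\vartheta+m\varphi)}$ by $i\omega_1p_l$, where
$$p_l(s):=l+mR(s),\qquad R:=\frac{\omega_2-c_h}{\omega_1}.$$
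The derivatives of $R$ are bounded uniformly in $h$. On sheared tori,
\begin{equation}\label{eq:R}
R'=\frac{\omega_1'}{\omega_1^2}\,(c_h-c).
\end{equation}
Near a resonant torus we thus have
\begin{equation}\label{eq:Rres}
R(s_h)=-\nu(s_h),\qquad R'(s_h)=0,\qquad R''(s_h)=\frac{q(s_h)}{\omega_1(s_h)}.
\end{equation}

The next lemma is proved with a regularized sign multiplier, a device familiar from resolvent estimates for shear flows (see, e.g., \cite{Wei}).

\begin{lemma}\label{lem:mult}
Let $Y$ be $f_h$ or $g_h$, and write $Y=\sum_lY_l(s)e^{i(l\vartheta+m\varphi)}$ on a shell $\{s\in I\}$. For $\eta\in(0,1]$, let $\varrho:=\eta\,(R'^2+h^2)^{1/2}$. Then
\begin{equation}\label{eq:mult}
\sum_l\int_{I\cap\{|p_l|\geq\varrho\}}|p_l|\,|Y_l|^2\,ds\leq\frac{Ch}\eta.
\end{equation}
Moreover, there is $A_0$ such that, for $A\geq A_0$,
\begin{equation}\label{eq:shear}
\sum_l\int_{I\cap\{|R'|\geq Ah\}}|Y_l|^2\,ds\leq CA^{-1/3}.
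\end{equation}
\end{lemma}

\begin{proof}
We work on a slightly larger shell. Let $W\in H^1$ have azimuthal number $m$ and be supported in its interior. By \eqref{eq:shell}--\eqref{eq:g},
$$|(w\cdot\nabla Y,W)|\leq Ch\big(\|W\|+h\|\nabla W\|\big).$$
Let $\mathrm{sg}(t):=\max(-1,\min(1,t))$, and let $\chi(s)\geq0$ be a cutoff equal to $1$ on $I$. We take $W$ with coefficients $W_l=\chi\,\mathrm{sg}(p_l/\varrho)\,Y_l$. Where $|p_l|\leq\varrho$, we have
$$h\,|\partial_s(p_l/\varrho)|\leq\frac{hm|R'|}{\varrho}+\frac{h|\varrho'|}{\varrho}\leq\frac C\eta.$$
By Parseval's identity, $\|W\|+h\|\nabla W\|\leq C/\eta$. On the other hand,
$$(w\cdot\nabla Y,W)=4\pi^2i\sum_l\int\chi\,p_l\,\mathrm{sg}(p_l/\varrho)\,|Y_l|^2\,ds,$$
and every integrand is non-negative. This proves \eqref{eq:mult}.

By \eqref{eq:mult}, the sets $\{|p_l|\geq\varrho\}$ contribute at most $C\eta^{-2}A^{-1}$ to \eqref{eq:shear}. To treat the rest, cover $I$ by adjacent intervals of length $h$, and let $J$ be one of them that meets $\{|R'|\geq Ah\}$. If $A_0$ is large, then on $J$ the function $R'$ has constant sign, $|R'|\geq h$, and $|R'|$ varies by a factor at most $2$. Since $p_l'=mR'$, the set $J\cap\{|p_l|<\varrho\}$ has length at most $C\eta h$ for each $l$. We also have
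$$\sup_J|Y_l|^2\leq Ch^{-1}\int_J\big(|Y_l|^2+h^2|Y_l'|^2\big)\,ds.$$
Summing over $J$ and $l$ and using \eqref{eq:shell}, we see that the sets $\{|p_l|<\varrho\}$ contribute at most $C\eta$. The choice $\eta=A^{-1/3}$ gives \eqref{eq:shear}.
\end{proof}

\begin{corollary}\label{cor:harm}
Consider a resonant torus, fix $A>0$ and let $I_h:=[s_h-Ah,s_h+Ah]$. For $Y=f_h$ or $Y=g_h$,
$$\sum_{l\neq n_h}\int_{I_h}|Y_l|^2\,ds\to0.$$
If the detuning is infinite, then also $\int_{I_h}|Y_{n_h}|^2ds\to0$.
\end{corollary}

\begin{proof}
Take $\eta=1$ in \eqref{eq:mult}. By \eqref{eq:Rres}, on $I_h$ we have $\varrho=O(h)$ and $p_l=l-m\nu(s_h)+O(h)$. For small $h$, this gives $|p_l|\geq1/4$ when $l\neq n_h$. If $|\sigma_h|\to\infty$, it also gives $|p_{n_h}|\geq h|\sigma_h|/C$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:limit}}
By \eqref{eq:shell}, the profiles of $f_h$ and $g_h$ and their $y$-derivatives are bounded in $L^2(\{|y|\leq A\})$ for small $h$, with a bound independent of $A$. By Corollary \ref{cor:harm}, each profile differs from its mean over $\vartheta$ by $o(1)$ in $L^2_{\rm loc}$. By Rellich's theorem in the variable $y$, a subsequence converges in $L^2_{\rm loc}$ to functions $f,g\in L^2(\R)$. The last assertion of the proposition follows from \eqref{eq:shell}.

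We now test \eqref{eq:f} and \eqref{eq:g} against
$$W=h^{-1/2}\chi(y)\,e^{i(n_h\vartheta+m\varphi)},\qquad\chi\in C_c^\infty(\R),$$
and we move all derivatives onto $W$. The volume element produces the same constant factor in every limit, and we omit it. By \eqref{eq:Rres},
$$h^{-1}(\omega_1p_{n_h})(s_h+hy)\longrightarrow\sigma+\tfrac12\kappa qy^2$$
locally uniformly in $y$. Since $h\nabla(n_h\vartheta+m\varphi)\to\kappa\bk$ on the torus, the profiles of $h\nabla W$ and $-h^2\Delta W$ converge uniformly to
$$\chi'\nabla\psi+i\kappa\chi\bk\qquad\text{and}\qquad\big(|\nabla\psi|^2D_y^2+2\kappa\,\nabla\psi\cdot\bk\,D_y+\kappa^2|\bk|^2\big)\chi.$$
Here the coefficients are evaluated on the torus and depend only on $\vartheta$. As $f$ and $g$ do not depend on $\vartheta$, integration replaces these coefficients by their means. The left-hand sides of \eqref{eq:f} and \eqref{eq:g} therefore converge to $(\zeta+i\sigma+\mathscr H)f$ and $(\zeta+i\sigma+\mathscr H)g$, tested against $\chi$.

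The right-hand side of \eqref{eq:f} converges to $\omega_1'g+f_0$. For \eqref{eq:g}, we use \eqref{eq:shell} and the fact that $w/\omega_1\to\bt$ on the torus:
$$2\int\nabla^2\psi\big(B,h\nabla\overline W\big)\,dx\longrightarrow2\int_\R f\Big(\big\langle\nabla^2\psi(\bt,\nabla\psi)\big\rangle\overline{\chi'}-i\kappa\big\langle\nabla^2\psi(\bt,\bk)\big\rangle\overline\chi\Big)dy.$$
The first mean vanishes, because $2\nabla^2\psi(\bt,\nabla\psi)=\partial_\vartheta|\nabla\psi|^2$. By \eqref{eq:coeff}, the limit is $i\kappa\alpha\int f\overline\chi\,dy$. This proves \eqref{eq:limit}. \qed

\subsection{Proof of Proposition \ref{prop:conc}}
Near a resonant torus, $|R'|\geq|s-s_h|/C$ by \eqref{eq:Rres}. Thus \eqref{eq:tail} follows from \eqref{eq:shear} and \eqref{eq:shell}.

Let $\mathfrak m$ be a weak limit of $|B|^2dx$. It is a probability measure, since the truncated fields are supported in the compact set $\overline\cD$. By \eqref{eq:g2}, we may assume that $|b|^2dx$ converges to a finite axisymmetric measure $\mathfrak n$. By \eqref{eq:g1}, $\mathfrak m=|u-c_0K|^2\,\mathfrak n$. We now exclude each part of $\overline\cD$ other than the resonant tori with finite detuning.

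\smallskip
\noindent 1. \emph{The axis.} The bound $\|b/r\|\leq C$ gives $\mathfrak n(\{r=0\})=0$.

\smallskip
\noindent 2. \emph{The set $Z$.} We have $w\cdot\nabla b=v\cdot\nabla b+im(\Omega-c_h)b$. Given $\eta>0$, let $\chi$ be a smooth axisymmetric function with values in $[0,1]$, equal to $1$ on $Z$ and supported in $\{|v|\leq\eta\}$. We apply \eqref{eq:g3} to $\chi(\Omega-c_h)$ and divide by $m$. By \eqref{eq:g2}, this gives
$$\int\chi\,(\Omega-c_0)^2\,d\mathfrak n\leq C\eta.$$
Since $\eta$ is arbitrary and $\Omega\neq c_0$ on $Z$, we get $\mathfrak n(Z)=0$.

\smallskip
\noindent 3. \emph{The orbits of $v$ that are not closed.} For real $\chi$, the real part of \eqref{eq:g3} gives $\int v\cdot\nabla\chi\,d\mathfrak n=0$. So $\mathfrak n$ is invariant under the flow of $v$. By the Poincar\'e recurrence theorem, $\mathfrak n$-almost every point is recurrent. The flow of $v$ preserves each meridional half-plane. By the Poincar\'e--Bendixson theory, a recurrent point of a planar flow is an equilibrium or lies on a periodic orbit. Together with steps 1 and 2, this shows that $\mathfrak n$ and $\mathfrak m$ are carried by the stream tori. These are covered by the interiors of countably many shells.

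\smallskip
\noindent 4. \emph{The tori that are not sheared.} Let $\chi(s)$ be a cutoff with values in $[0,1]$, supported in the interior of a shell. We pair \eqref{eq:f} with $\chi^2f_h$ and take real parts. The transport term vanishes, and $\Re(-h^2\Delta f_h,\chi^2f_h)\geq-C_\chi h$ by \eqref{eq:shell}. Since $\|F\|=o(h)$,
$$\Re\zeta\ \limsup_{h\to0}\|\chi f_h\|^2\leq C\sup_{\supp\chi}|\omega_1'|,$$
with $C$ independent of $\chi$. We can take $\chi=1$ on a given compact subset of $\{\omega_1'=0\}$ while making the right-hand side arbitrarily small. As $\Re\zeta>0$, it follows from \eqref{eq:shell} that $\mathfrak m(\{\omega_1'=0\})=0$.

\smallskip
\noindent 5. \emph{The sheared tori that are not resonant.} Near such a torus, $|R'|$ is bounded below, by \eqref{eq:R}. Letting $h\to0$ and then $A\to\infty$ in \eqref{eq:shear}, we see that $\mathfrak m$ vanishes near the torus.

\smallskip
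\noindent 6. \emph{The resonant tori with infinite detuning.} Each of these has zero mass, by \eqref{eq:tail}, Corollary \ref{cor:harm} and \eqref{eq:shell}. There are at most countably many of them, so the proof is complete. \qed

\section{Genericity of dynamo action}\label{sec:generic}

\subsection{Tori close to an elliptic ring}
An \emph{elliptic ring} is a circle in $\cD\cap\{r>0\}$ that corresponds to a non-degenerate local extremum of $\psi$ in the meridional section.

\begin{lemma}\label{lem:ring}
Let $s_1$ be the value of $\psi$ on an elliptic ring. On the surrounding tori, $\omega_1$ and $\omega_2$ are smooth functions of $s$ up to $s=s_1$, and $\omega_1(s_1)>0$. If $\omega_1'(s_1)\,\omega_2'(s_1)\neq0$, then $a|q|<2|\alpha\omega_1'|$ on all tori close enough to the ring.
\end{lemma}

\begin{proof}
In the meridional section, $v$ is the Hamiltonian field of $\psi$ for the area form $r\,dr\,dx_3$. By the isochore Morse lemma \cite{CV}, there are smooth coordinates $X\in\R^2$, centred at the extremum, in which the area form is standard and $\psi$ is a smooth function of $|X|^2$ with non-zero derivative. Up to orientation, we can take for $\vartheta$ the polar angle of $X$. Then $\omega_1$ is a smooth positive function of $|X|^2$, and the circular mean $\omega_2$ of $\Omega$ is a smooth function of $|X|^2$. The equation $\omega_1\partial_\vartheta(\varphi-\phi)=\omega_2-\Omega$ has a solution that is smooth in $X$, so we may assume that $\nabla\varphi$ is bounded.

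Suppose that $\omega_1'(s_1)\neq0$. As $s\to s_1$, the functions $\nu$ and $q$ stay bounded and $a\to0$. To find the limit of $\alpha$, we write $\bt=v/\omega_1+O(1)K$. The vector $(\nabla^2\psi)K=e_3\times\nabla\psi$ is parallel to $K$ and has size $O(|X|)$. Since $K\cdot\bk=1$ and $v=O(|X|)$, we get
$$\nabla^2\psi(\bt,\bk)=\nu\,\nabla^2\psi(v/\omega_1,\nabla\vartheta)+O(|X|).$$
In the coordinates $X$, the endomorphism $(v/\omega_1)\otimes d\vartheta$ is the orthogonal projection onto the angular direction. Its mean over a circle is half the identity. Hence $\alpha\to-\nu\Delta\psi$, where $\Delta\psi$ is evaluated on the ring and equals the trace of the meridional Hessian there. This trace is non-zero because the Hessian is definite. Therefore $\alpha\omega_1'\to\omega_2'(s_1)\Delta\psi\neq0$, whereas $a|q|\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:generic}(a)}
Let $\mathcal G$ be the set of flows that have a sheared torus satisfying conditions (i) and (ii) of Assumption \ref{ass:T}. By Corollary \ref{cor:rate}, it suffices to show that $\mathcal G$ is open and dense.

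A stream torus persists under small perturbations of $u$, and the quantities \eqref{eq:nucq} and \eqref{eq:coeff} vary continuously. Condition (ii) says that $|v|^2+(\Omega-c_0)^2>0$ on $\overline\cD$. Thus $\mathcal G$ is open. To prove density, we make three arbitrarily small perturbations of a given flow.

\smallskip
\noindent 1. Let $\varpi$ be a smooth axisymmetric function, positive in $\cD$ and zero on $\partial\cD$. We replace $\psi$ by $\psi+r^2\Psi$, where
$$\Psi=\varpi^2\,(t_0+t_1r^2+t_2x_3).$$
This adds to $v$ the smooth field $2\Psi e_3+\nabla\Psi\times K$, which vanishes on $\partial\cD$. The differentials of $r^2\varpi^2$, $r^4\varpi^2$ and $r^2x_3\varpi^2$ span the cotangent plane at each point of the meridional section. By parametric transversality, for almost every $(t_0,t_1,t_2)$ the new function $\psi$ is a Morse function on this section, and the zeros of $v\cdot e_3$ on $\cD\cap\{r=0\}$ are simple. Then $Z\cap\cD$ is a countable union of circles and points. So $\Omega(Z)$ is countable, for every axisymmetric $\Omega$ vanishing on $\partial\cD$.

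The boundary of the section is connected and piecewise smooth, and $\nabla\psi=K\times u$ vanishes on it. So $\psi$ is constant on this boundary and has an interior extremum. This gives an elliptic ring, on which $\psi=s_1$, say.

\smallskip
\noindent 2. Let $\chi$ be a cutoff that is supported near this ring, depends only on $\psi$ there, and equals $1$ in a smaller neighbourhood. We replace $\psi$ by $\psi+t\chi\,(\psi-s_1)^2$ with $t$ small. This leaves $Z$ unchanged and adds $2t\omega_1(s_1)$ to $\omega_1'(s_1)$. So we can arrange that $\omega_1'(s_1)\neq0$.

\smallskip
\noindent 3. We add $\chi\,\big(t'(\psi-s_1)+t''(\psi-s_1)^2\big)$ to $\Omega$. This adds the same function to $\omega_2$. We choose $t'$ so that $\omega_2'(s_1)\neq0$, and then $t''$ so that $q(s_1)\neq0$.

\smallskip
By Lemma \ref{lem:ring}, condition (i) now holds on all tori close to the ring. On these tori $c$ is strictly monotone, and $\Omega(Z)$ is countable. Hence one of them satisfies (ii). \qed

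\subsection{Proof of Theorem \ref{thm:generic}(b)}
Here $\psi=r^2(1-|x|^2)^2$ and $\Omega=\tau(1-|x|^2)$. The set $Z$ consists of the unit sphere and the elliptic ring $\{r^2=\frac13,\ x_3=0\}$, on which $\psi=s_1=\frac4{27}$. So $\Omega(Z)=\{0,\frac23\tau\}$.

For $0<s<s_1$, let $T(s)$ be the period of $v$, and let $\Theta(s)$ be the integral of $1-|x|^2$ over one period. Then $\omega_1=2\pi/T$ and $\omega_2=\tau\Theta/T$. By \eqref{eq:angles}, $2\pi T$ and $2\pi\Theta$ are minus the $s$-derivatives of the integrals of $1$ and $1-|x|^2$ over $\{\psi>s\}$. In spherical coordinates, with $\xi=|x|^2$ and $P(\xi)=\xi(1-\xi)^2$, this gives
$$T(s)=\frac12\int\frac{d\xi}{(1-\xi)\sqrt{P(\xi)-s}},\qquad\Theta(s)=\frac12\int\frac{d\xi}{\sqrt{P(\xi)-s}}.$$
Both integrals are taken over $\{\xi\in(0,1)\mid P(\xi)>s\}$.

We have $P(\frac13+z)=s_1-z^2+z^3$. Setting $t=z\sqrt{1-z}$, we find $z=t+\frac12t^2+\frac58t^3+O(t^4)$, and
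$$\frac{d\xi}{dt}=1+t+\frac{15}8t^2+O(t^3),\qquad\frac1{1-\xi}\frac{d\xi}{dt}=\frac32\Big(1+\frac52t+\frac{51}8t^2+O(t^3)\Big).$$
Consequently, with $\eta=s_1-s$,
$$T=\frac{3\pi}4\Big(1+\frac{51}{16}\eta+O(\eta^2)\Big),\qquad\Theta=\frac\pi2\Big(1+\frac{15}{16}\eta+O(\eta^2)\Big).$$
Thus $\omega_1'(s_1)=\frac{17}2$ and $\omega_2'(s_1)=\frac32\tau$, and Lemma \ref{lem:ring} applies.

It remains to check that $q$ does not vanish identically near the ring. If it did, $\nu$ and $c$ would be constant there. By analyticity, we would then have $\tau\Theta+2\pi\nu=cT$ on all of $(0,s_1)$, with these constants. As $s\to0$, both integrals diverge at $\xi=1$ and nowhere else, so $\Theta\to\infty$ and $\Theta/T\to0$. This forces $c=0$, and then $\Theta$ is constant, a contradiction.

Condition (i) therefore holds on an interval of tori. On this interval $c$ is strictly monotone, so (ii) fails for at most two of them. Corollary \ref{cor:rate} concludes the proof. \qed

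\appendix
\section{The field near the wall}\label{app:wall}

Near the wall the fluid is almost at rest, while the field oscillates in time at a frequency of order $h^{-1}$. The resulting skin effect explains why the boundary condition does not appear in \eqref{eq:main}.

\begin{lemma}\label{lem:wall}
Let $(B,\zeta_h,F)$ be an admissible sequence. There are axisymmetric functions $\chi_h\in C_c^\infty(\cD)$, equal to $1$ at distance at least $h^{3/2}$ from the wall, such that $\|B-\chi_hB\|_{L^2(\mathcal O)}=O(h^\infty)$ and $\chi_hB$ is a smooth solution of \eqref{eq:B}.
\end{lemma}

\begin{proof}
Let $\lambda=-imc_h+h\zeta_h$ and $J=\curl B$. Since $c_0\neq0$, we have $|\lambda|\geq h^{-1}/C$ and $\Re\lambda\geq0$ for small $h$. By \eqref{eq:form}, for $W\in V$,
\begin{equation}\label{eq:weak}
\lambda(B,W)+\int_\cD(\varepsilon J-u\times B)\cdot\curl\overline W\,dx=(F,W).
\end{equation}

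\noindent 1. The identity \eqref{eq:weak} also holds for every $W\in C_c^\infty(\cD)^3$. Indeed, the Leray projection of $W$ in $\mathcal O$ belongs to $V$. It has the same curl as $W$ and the same inner products with $B$ and $F$. Consequently,
\begin{equation}\label{eq:strong}
\lambda B+[u,B]-\varepsilon\Delta B=F\qquad\text{in }\cD,
\end{equation}
and $B$ is smooth in $\cD$ by elliptic regularity. Note that $\lambda B+[u,B]=h\zeta_hB+[w,B]$.

\smallskip
\noindent 2. Let $\delta:=h^{3/2}=\varepsilon^{1/2}$, let $\mathrm d(x):=\dist(x,\R^3\setminus\cD)$, and let $\mathcal O_l:=\mathcal O\cap\{\mathrm d\leq l\delta\}$. For a fixed integer $l\geq1$, choose a smooth cutoff $\chi$, equal to $1$ on $\mathcal O_l$ and supported in $\mathcal O_{l+1}$, with $|\nabla\chi|\leq C/\delta$. Then $(1-\chi^2)B\in C_c^\infty(\cD)^3$. By step 1, we may take $W=\chi^2B$ in \eqref{eq:weak}.

On $\mathcal O_{l+1}\cap\cD$ we have $F=0$ and, by the no-slip condition, $|u|\leq C_l\delta$. Hence
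$$\Big|\lambda\|\chi B\|^2+\delta^2\|\chi J\|^2\Big|\leq C_l\Big(\delta\|\chi J\|\,\|B\|_{L^2(\mathcal O_{l+1})}+\|B\|_{L^2(\mathcal O_{l+1})}^2\Big).$$
Since $\Re\lambda\geq0$, the left-hand side is at least $2^{-1/2}\big(|\lambda|\,\|\chi B\|^2+\delta^2\|\chi J\|^2\big)$. It follows that
$$\|B\|^2_{L^2(\mathcal O_l)}\leq C_l\,h\,\|B\|^2_{L^2(\mathcal O_{l+1})}.$$
By iteration, $\|B\|_{L^2(\mathcal O_1)}=O(h^\infty)$.

\smallskip
\noindent 3. Interior elliptic estimates for \eqref{eq:strong}, on balls of radius comparable to $\delta$, lose only a fixed power of $h$ for each derivative. Hence every derivative of $B$ is $O(h^\infty)$, uniformly on $\{\delta/4\leq\mathrm d\leq3\delta/4\}$.

It follows that $r^{-l}B$ and $r^{-l}\nabla B$ are $O(h^\infty)$ on $\{\delta/3\leq\mathrm d\leq2\delta/3\}$, for every fixed $l$. This is immediate where $r\geq\delta/12$. Where $r<\delta/12$, we apply Taylor's formula on the horizontal segment joining the point to the axis. This segment lies in the larger layer, and $B$ vanishes to order $m-1$ on the axis.

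Finally, let $\chi_h$ be a fixed smooth function of $\mathrm d/\delta$, equal to $0$ for $\mathrm d\leq\delta/3$ and to $1$ for $\mathrm d\geq2\delta/3$. The errors in \eqref{eq:B} are
$$\mathcal N=(w\cdot\nabla\chi_h)B-h^3\big(2\nabla\chi_h\cdot\nabla B+(\Delta\chi_h)B\big),\qquad\mathcal N'=B\cdot\nabla\chi_h,$$
and both are negligible.
\end{proof}

\end{document}
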